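\documentclass[10pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\numberwithin{equation}{section}

\begin{document}

\title[A global attractor in three dimensions]{A global attractor for the three-dimensional defocusing cubic Schr\"odinger equation with a potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation
$$i\partial_tu+\Delta u=V(x)u+|u|^2u$$
in $\R^3$, with a real decaying potential of arbitrary size. We show that one compact subset of $\dot H^1\cap L^4$, depending only on $V$, attracts every $H^1$ solution once a free wave has been subtracted. No symmetry or spectral condition is imposed. This is the three-dimensional counterpart of a theorem of Tao on radial solutions in dimension $d\geq11$. In contrast with that case, the attractor is in general unbounded in $L^2$. The proof combines Morawetz multipliers with an induction on the spatial scale.
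\end{abstract}

\maketitle

\section{Introduction}

Let $V:\R^3\to\R$ be a decaying potential, and consider the defocusing cubic Schr\"odinger equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u=F(u),\qquad F(u)=Vu+|u|^2u .
\end{equation}
It conserves the mass $\|u\|_2^2$ and the energy
$$E(u)=\int\tfrac12|\nabla u|^2+\tfrac12V|u|^2+\tfrac14|u|^4 ,$$
whose natural domain is
$$\X=\dot H^1(\R^3)\cap L^4(\R^3).$$
By a solution we mean a function $u\in C(\R;H^1)$ satisfying \eqref{nls}. Under the assumption stated below, every datum in $H^1$ generates a solution, which is bounded in $H^1$ and unique among weak solutions in $L^\infty_{loc}(\R;H^1)$; see \cite{C}, \cite{K}.

For $V=0$, Ginibre and Velo \cite{GV} proved that $e^{-it\Delta}u(t)$ converges in $H^1$ as $t\to\pm\infty$. If $-\Delta+V$ has a negative eigenvalue, there are standing waves \cite{RW} and scattering fails. One may then ask whether there is a \emph{global} attractor: a single compact set, independent of the size of the data, which every solution approaches after its radiation has been removed.

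Tao \cite{T3}, answering a question of Weinstein, constructed such a set in $H^1(\R^d)$ for radial solutions, intercritical powers and $V\in C_0^\infty$, in dimension $d\geq11$. He notes that this bound can be lowered somewhat. However, the argument needs $d\geq5$ at two essential points. The first is the double Duhamel formula of \cite{T2}, which gives compactness for a fixed bound on the data. The second is the virial identity with weight $|x|^4$, which gives a universal bound on the mass.

In three dimensions the earlier results are of a different kind. For radial solutions of the focusing cubic equation that stay bounded in $H^1$, Tao \cite{T1} obtained an attractor in the $\dot H^1$ topology which depends on that bound. Liu and Soffer \cite{LS} and Soffer and Wu \cite{SW} developed a general decomposition into a free wave and a weakly localized part, and Hassell, Jia and Wu \cite{HJW} studied scattering in space-time cones. For one-dimensional results on the localized part see \cite{SS1}, \cite{SS2}. We know of no earlier attractor for \eqref{nls} that is independent of the data, even in the radial case.

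In this paper we construct the global attractor for \eqref{nls}, without symmetry. The main obstacle is that the mass of the non-radiating part has no universal bound, so that estimates depending on the $H^1$ norm cannot give the result. We work under the following hypothesis.

\begin{ass}\label{ass}
The potential $V\in C^1(\R^3)$ is real, and for some $\sigma>2$
$$|V(x)|+(1+|x|)|\nabla V(x)|\leq C(1+|x|)^{-\sigma}.$$
\end{ass}

We call a solution $U$ \emph{non-radiating} if $\{U(t):t\in\R\}$ is precompact in $\X$, and we put
$$\K=\{U(0):\ U\text{ is non-radiating}\}\subset H^1 .$$
This set is invariant under the flow. The first theorem concerns one solution at a time.

\begin{thm}\label{thmA}
Let Assumption \ref{ass} hold and let $u$ be a solution. There is a unique $u_+\in H^1$ such that
$$\{u(t)-e^{it\Delta}u_+:\ t\geq0\}$$
is precompact in $\X$. All limit points of $u(t)-e^{it\Delta}u_+$ as $t\to+\infty$ belong to $\K$.
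\end{thm}

Our main result says that $\K$ itself is precompact.

\begin{thm}\label{thmB}
Let Assumption \ref{ass} hold. The closure $\overline\K$ of $\K$ in $\X$ is compact, and
\begin{equation}\label{decay}
\int_{|x|>R}|\nabla\phi|^2\leq CR^{-4/5},\qquad \phi\in\overline\K,\quad R\geq1,
\end{equation}
where $C$ depends only on $V$. Every solution $u$ satisfies
\begin{equation}\label{attract}
\lim_{t\to+\infty}\operatorname{dist}_{\X}\big(u(t)-e^{it\Delta}u_+,\ \overline\K\,\big)=0 .
\end{equation}
If $-\Delta+V$ has a negative eigenvalue, then no bounded subset of $H^1$ can replace $\overline\K$ in \eqref{attract}.
\end{thm}

\begin{remark}
The quantity $E(u)-\frac12\|\nabla u_+\|_2^2$ is the energy of any limit point in Theorem \ref{thmA}. It is therefore bounded by a constant depending only on $V$. Thus every solution radiates all but a bounded amount of its energy.
\end{remark}

\begin{remark}
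The last assertion of Theorem \ref{thmB} shows that the $H^1$ statement of \cite{T3} is false in three dimensions. We do not decide whether, for an individual solution, $u(t)-e^{it\Delta}u_+$ is also precompact in $L^2$. Nor do we show that $\K$ consists of standing waves, as soliton resolution would predict.
\end{remark}

The idea of testing non-radiating solutions with virial identities comes from \cite{T3}. The multiplier method goes back to Morawetz \cite{M}, and we measure solutions on dyadic shells in a time-dependent form of the Morrey--Campanato norm of Perthame and Vega \cite{PV}. The splitting into incoming and outgoing waves is due to Enss \cite{E}, and was used for radial nonlinear waves in \cite{T1}.

The proof of Theorem \ref{thmB} has four steps.
\begin{itemize}
\item[1.] A family of Morawetz multipliers bounds the energy of non-radiating solutions. It also carries a scale-invariant space-time bound from one shell to smaller ones.
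\item[2.] A reflection across a plane turns this bound into smallness of a critical Strichartz norm.
\item[3.] The absence of radiation then improves the space-time bound, so that the argument can be repeated on the next smaller shell.
\item[4.] The induction starts at a radius depending on the solution and ends at a radius depending only on $V$. This gives compactness.
\end{itemize}
Theorem \ref{thmA} is proved in Section \ref{secA}. The linear estimates and the multiplier inequality are collected in the Appendix.

\medskip
{\bf Notation.} Constants depend only on $V$ unless stated otherwise; $C_U$ may also depend on $U$. We write $r=|x|$, $A_L=\{L/2<r\leq L\}$ and $\delta_hf=f(\cdot+h)-f$. The letter $J$ denotes a time interval, and $L^qL^p$ stands for $L^q_tL^p_x$. We set
$$\St=L^\infty L^2\cap L^{8/3}L^4,\qquad \N=L^{8/5}L^{4/3},$$
and we write $\St(J)$, $\N(J)$ for these norms on $J\times\R^3$. Sums over $L$, $R$ or $n$ are dyadic.

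\section{Proof of Theorem \ref{thmB}}

Throughout this section $U$ is a non-radiating solution. Put
$$e=|\nabla U|^2+\frac{|U|^2}{r^2}+|U|^4,$$
$$S(L)=\sup_{|J|=L^2}\frac1L\int_J\int_{A_L}e,\qquad Z(L)=\sup_{|J|=L^2}\|U\|_{L^8L^4(J\times A_L)} .$$
If $U$ is replaced by $\rho U(\rho^2t,\rho x)$, then $S(L)$ and $Z(L)$ become $S(\rho L)$ and $Z(\rho L)$.

\subsection{A priori estimates}

\begin{pro}\label{apriori}
The following estimates hold.
\begin{itemize}
\item[(i)] $\sup_t\|U(t)\|_\X\leq C$.
\item[(ii)] $S(L)\leq C_U/L$ for $L\geq1$, and $Z(L)\to0$ as $L\to\infty$.
\item[(iii)] There is $\ell_0=\ell_0(V)$ such that, for $\ell_0\leq\ell\leq\rho$ and $|J|=\rho^2$,
$$\frac{\ell}{\rho^2}\int_J\int_{A_\ell}e\lesssim\Big(\frac\ell\rho\Big)^{1/2}S(2\rho)+(\log\ell)^{-3/4}.$$
\end{itemize}
\end{pro}

\begin{proof}
We use Lemma \ref{morawetz} and its notation.

(i) Take $\varepsilon=0$ and $\chi=1$. Since $\M_\ell$ is bounded in time, \eqref{mor2} gives
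$$\limsup_{T\to\infty}\frac1T\int_0^T\int_{A_\ell}e\lesssim\min(\ell,\ell^{-1}).$$
By compactness of the orbit, finitely many dyadic shells carry all but one unit of $\int|\nabla U|^2+|U|^4$ at every time. Summing over these shells, we find a time at which this integral is at most $C$. Conservation of energy and the bound $|\int V|U|^2|\leq\|V\|_2\|U\|_4^2$ give (i).

(ii) Take $\varepsilon=1$ and $\chi=1$. As the mass is finite, \eqref{mor1} gives $\M_\ell'\geq\D_\ell-C_U\ell^{-3}$. Moreover $|\partial_\ell\varphi|=r\varphi'/\ell$ and $r^2\varphi'\lesssim\ell$, so
$$|\partial_\ell\M_\ell|\leq C_U(\D_\ell/\ell)^{1/2}.$$
We let the scale depend on time, as in the exterior Morawetz estimates of \cite{SS1}, and put $\ell(t)=(L^2+|t-t_0|)^{1/2}$. Then $|\ell'|\leq1/\ell$, and
$$\frac d{dt}\M_{\ell(t)}(t)\geq\tfrac12\D_{\ell(t)}(t)-C_U\ell(t)^{-3}.$$
By compactness, $|\M_\ell|\leq\|U\|_2\|\varphi\nabla U\|_2\to0$ as $\ell\to\infty$, uniformly in $t$. Integration over $\R$ gives $S(L)\leq C_U/L$. Finally,
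$$Z(L)^8\leq LS(L)\sup_t\|U(t)\|^4_{L^4(A_L)}\to0 .$$

(iii) Take $\varepsilon=(\log\ell)^{-3/4}$, so that $\ell^{-\varepsilon}\lesssim\varepsilon$, and take the cutoff $\chi$ at scale $\rho$. We apply \eqref{mor2} at the two scales $\ell$ and $\rho$, with the same $\varepsilon$ and $\chi$.

On the support of $\chi$ we have $\varphi_\ell\leq(r/\ell)^{1+\varepsilon}$ and $\varphi_\rho'/(\rho+r)\gtrsim r^{1+\varepsilon}\rho^{-3-\varepsilon}$. Also $\Im(\bar U\partial_rU)=\Im(\bar UD_\rho U)$. Hence
\begin{equation}\label{Mbound}
|\M_\rho|\lesssim\rho^2\D_\rho,\qquad|\M_\ell|\lesssim\rho^2(\rho/\ell)^{1+\varepsilon}\D_\rho .
\end{equation}
Multiply \eqref{mor2} by $\omega(t)=e^{-|t-t_0|/(\Lambda\rho^2)}$ and integrate. At scale $\rho$, the term $\int|\omega'||\M_\rho|$ is absorbed by \eqref{Mbound} if $\Lambda$ is a large constant. We get $\int\omega\D_\rho\lesssim\varepsilon+S(2\rho)$. At scale $\ell$ we then obtain
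$$\int\omega\D_\ell\lesssim(\rho/\ell)^{1+\varepsilon}\big(\varepsilon+S(2\rho)\big)+\varepsilon\rho^2/\ell^2 .$$
Multiplication by $\ell^2/\rho^2$ gives (iii), because $\varepsilon\leq1/2$.
\end{proof}

\subsection{Smallness of the critical norm}\label{seccrit}

Fix a smooth radial partition of unity $\{\chi_L\}$, with $\chi_L=\chi_1(\cdot/L)$ supported in $A_L\cup A_{2L}$. Let $\eta>0$ be a small constant. We say that $U$ is \emph{controlled beyond $\rho$} if
$$S(L)\leq(\log L)^{-1/2}\quad\text{and}\quad Z(L)\leq\eta\qquad\text{for all dyadic }L\geq\rho .$$
The induction step is the following.

\begin{pro}\label{step}
There are $\eta>0$ and a dyadic $\rho_0$, depending only on $V$, with the following property. If $\rho\geq\rho_0$ is dyadic and $U$ is controlled beyond $2\rho$, then $U$ is controlled beyond $\rho$. Moreover, for dyadic $L\geq\rho$,
\begin{equation}\label{stepdecay}
\sup_t\|\nabla U(t)\|_{L^2(A_L)}+\sup_{|J|=L^2}\|\nabla(\chi_LF(U))\|_{\N(J)}\leq C(\rho)L^{-2/5},
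\end{equation}
with $C(\rho)$ independent of $U$.
\end{pro}

The proof occupies this subsection and the next. Implicit constants do not depend on $\eta$, $\rho$ or $U$. We choose $\eta$ first, and then take $\rho_0$ large.

Let $\kappa=(\log\rho)^{-1/2}$, and let $\lambda$ be a dyadic number comparable to $(\log\rho)^{-1/4}$. Replace $U$ by $\rho U(\rho^2t,\rho x)$ and $V$ by $\rho^2V(\rho x)$, keeping the same letters. The hypothesis and Proposition \ref{apriori}(iii) become
\begin{equation}\label{outer}
S(L)\leq\kappa,\quad Z(L)\leq\eta\qquad(L\geq2),
\end{equation}
\begin{equation}\label{inner}
L\int_J\int_{A_L}e\lesssim L^{1/2}\kappa\qquad(\lambda/8\leq L\leq1,\ |J|=1).
\end{equation}
Here we used $(\log\rho)^{-3/4}\lesssim\lambda^{1/2}\kappa$. In particular
\begin{equation}\label{Sall}
S(L)\lesssim\kappa\max(1,L^{-3/2})\lesssim\alpha:=\kappa\lambda^{-3/2}\qquad(L\geq\lambda/8),
\end{equation}
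and $\alpha\to0$ as $\rho\to\infty$. The rescaled potential satisfies
\begin{equation}\label{Vsmall}
|V|+r|\nabla V|\leq\nu r^{-2}\quad(r\geq\lambda/16),\qquad\nu=C(\lambda\rho)^{2-\sigma}.
\end{equation}

\begin{lem}\label{critical}
We have $Z(L)\leq\eta$ for all dyadic $L\geq\lambda/2$.
\end{lem}

\begin{proof}
Fix $J$ with $|J|=1$. Let $\psi\in C_0^\infty(\{r<2\})$ equal $1$ for $r\leq1$, and put $v=\psi U$. Then
$$(i\partial_t+\Delta)v=(V+|U|^2)v+c,$$
where $c$ is supported in $A_2$ and $\|c\|_{L^2L^2(J\times\R^3)}\lesssim\kappa^{1/2}$. By \eqref{outer} and \eqref{inner},
$$\int_J\int_{r>\lambda/16}|\nabla v|^2+|v|^2\lesssim\kappa\lambda^{-1/2}.$$
We can therefore choose $b\in(\lambda/16,\lambda/8)$ and $t_1\in J$ such that, with $\Pi=\{x_1>b\}$,
\begin{equation}\label{goodplane}
\int_J\int_{\partial\Pi}|\nabla v|^2+\|v(t_1)\|^2_{H^1(\Pi)}\lesssim\alpha .
\end{equation}
We shall estimate $v$ on $\Pi$ using only its values on $\Pi$. Translate so that $b=0$, write $x=(x_1,x')$, and let $k=|\nabla_{x'}|$. We use the reflection associated with the Robin operator $\partial_1-k$. For $f$ on $\Pi$, set $\mathcal Ef=f$ on $\Pi$ and
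$$\mathcal Ef(-x_1)=f(x_1)-2k\int_0^{x_1}e^{-k(x_1-s)}f(s)\,ds,\qquad x_1>0 .$$

Equivalently, $\mathcal Ef=T(f\one_\Pi)$ with $T=I+\mathcal Rm(D)$, where $\mathcal R$ is the reflection in $x_1$ and
$$m(\xi)=\frac{i\xi_1-|\xi'|}{i\xi_1+|\xi'|}=\frac{(\xi_1+i|\xi'|)^2}{|\xi|^2}.$$
The operator $m(D)$ is a polynomial in the Riesz transforms of $\R^3$ and of $\R^2$. Thus $T$ is bounded on $L^p$ for $1<p<\infty$, and it commutes with $e^{it\Delta}$. The function $(\partial_1-k)\mathcal Ef$ is odd in $x_1$, so $\mathcal E$ is also bounded from $H^1(\Pi)$ to $H^1(\R^3)$.

Differentiating the definition twice gives
$$\Delta\mathcal Ef=\mathcal E\Delta f+2\big(\delta_0(x_1)-\one_{x_1<0}\,ke^{kx_1}\big)\gamma,\qquad\gamma=(\partial_1-k)f|_{x_1=0}.$$
We apply this to $v$. This is justified by first mollifying in $(t,x')$, after which the equation gives $\partial_1^2v\in L^2$. We obtain
$$(i\partial_t+\Delta)\mathcal Ev=T\big(\one_\Pi(V+|U|^2)v\big)+T(\one_\Pi c)+B,$$
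where
$$\widehat B(t,\xi)=\frac{-2i\xi_1}{|\xi'|-i\xi_1}\,\widehat\gamma(t,\xi'),\qquad\|\gamma\|^2_{L^2(J\times\R^2)}\lesssim\alpha .$$

Let $\widetilde\gamma(\tau,\xi')=\int_Je^{is\tau}\widehat\gamma(s,\xi')\,ds$. The change of variable $\tau=|\xi|^2$ in the $\xi_1$ integral gives
$$\Big\|\int_Je^{-is\Delta}B(s)\,ds\Big\|^2_{\dot H^{1/2}}\lesssim\int|\xi_1|\,|\widetilde\gamma(|\xi|^2,\xi')|^2\,d\xi\lesssim\|\gamma\|^2_{L^2}.$$
The free flow maps $\dot H^{1/2}$ into $L^8L^4$. By the Christ--Kiselev lemma, the Duhamel integral of $B$ is therefore $O(\alpha^{1/2})$ in $L^8L^4$. By \eqref{half} and \eqref{goodplane}, so are the contributions of $T(\one_\Pi c)$ and of $\mathcal Ev(t_1)$.

Let $y(t)$ be the $L^8L^4$ norm of $v$ on $\Pi$ between the times $t_1$ and $t$. On the support of $v$ we have $|U|^2\leq|v|^2+|U|^2\one_{A_2}$. Hence \eqref{exotic}, \eqref{outer} and \eqref{Vsmall} yield
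$$y\lesssim\alpha^{1/2}+(y^2+\eta^2+\nu\lambda^{-1/2})\,y .$$
For $\eta$ small and $\rho$ large, continuity gives $y\lesssim\alpha^{1/2}$ on $J$. The same argument applies in each of the six coordinate directions, and the resulting half-spaces cover $\{r>\lambda/4\}$. Thus $Z(L)\lesssim\alpha^{1/2}$ for $\lambda/2\leq L\leq1$. This is less than $\eta$ when $\rho$ is large.
\end{proof}

\subsection{Improvement of the space-time bound}

We keep the setting of Subsection \ref{seccrit}, and we may assume $\nu\leq\eta^2$. Put
$$G_L=\chi_LF(U),\qquad q_h(L)=\sup_{|J|=L^2}\|\delta_hG_L\|_{\N(J)},$$
$$\beta=\eta\kappa^{1/2},\qquad w(L)=\begin{cases}L^{-7},&L\leq1,\\ L^{-2/5},&L\geq1.\end{cases}$$
Let $\widetilde A_L=\{L/4<r\leq4L\}$ and $\widetilde S(L)=S(L/2)+S(L)+S(2L)+S(4L)$.

\begin{lem}\label{local}
For $L\geq\lambda$ and $|h|\leq\lambda/100$,
\begin{align}
q_h(L)&\lesssim\eta^2\sup_{|J|=L^2}\|\delta_hU\|_{\St(J\times\widetilde A_L)}+\beta|h|\,w(L),\label{q1}\\
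q_h(L)&\lesssim|h|^{1/2}\,\widetilde S(L)^{1/2}.\label{q2}
\end{align}
If in addition $L\leq1$, then $q_h(L)\lesssim\min(|h|^{1/2},\rho^2|h|)$.
\end{lem}

\begin{proof}
Let $W=|U|^2+\nu r^{-2}$ and $|J|=L^2$. We have $\||U|^3\|_\N\leq\|U\|^2_{L^4L^4}\|U\|_{L^8L^4}$. So Lemma \ref{critical} and H\"older's inequality give
$$\|W\|_{L^4L^2(J\times\widetilde A_L)}\lesssim\eta^2,\qquad\|WU\|_{\N(J\times\widetilde A_L)}\lesssim\eta L^{1/2}\widetilde S(L)^{1/2}.$$
By \eqref{Vsmall}, we have pointwise
$$|\delta_hG_L|\lesssim\big(W+W(\cdot+h)\big)|f|+\frac{|h|}L\big(|WU|+|WU|(\cdot+h)\big).$$
Here $f$ may be either $\chi_L(\cdot+h)\delta_hU$ or $\delta_h(\chi_LU)$, since these differ by $U\delta_h\chi_L$. Therefore
\begin{equation}\label{q0}
\|\delta_hG_L\|_{\N(J)}\lesssim\eta^2\|f\|_{\St(J)}+\eta|h|L^{-1/2}\widetilde S(L)^{1/2}.
\end{equation}
The first choice of $f$, together with \eqref{Sall}, gives \eqref{q1}.

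For \eqref{q2}, rescale to $L=1$. Choose $t_1\in J$ with $\|\chi_1U(t_1)\|_{H^1}\lesssim\widetilde S^{1/2}$. The function $\chi_1U$ solves the Schr\"odinger equation with source $G_1+[\Delta,\chi_1]U$, and the commutator is $O(\widetilde S^{1/2})$ in $L^2L^2$. By \eqref{half} and the Strichartz estimates,
$$\|\delta_h(\chi_1U)\|_{\St(J)}\lesssim|h|^{1/2}\widetilde S^{1/2}+\|\delta_hG_1\|_{\N(J)}.$$
Insert this in \eqref{q0}, with the second choice of $f$, and absorb the last term.

Finally, let $L\leq1$. Then \eqref{q2} and \eqref{Sall} give $q_h(L)\lesssim|h|^{1/2}$. Proposition \ref{apriori}(i) and \eqref{short}, after rescaling, give $\|\nabla U\|_{\St(J)}\lesssim\rho^{3/2}$ for $|J|\leq1$. Hence $q_h(L)\lesssim\rho^2|h|$ by \eqref{q0}.
\end{proof}

The next lemma uses the absence of radiation in both time directions.

\begin{lem}\label{norad}
For dyadic $R\geq2^7\lambda$, $|J|=R^2$ and $|h|\leq\lambda/100$,
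\begin{equation}\label{rep1}
\|\delta_hU\|_{\St(J\times A_R)}\lesssim\sum_{L\geq R/64}q_h(L)+\beta|h|\,w(R).
\end{equation}
For $|J|=1$,
\begin{equation}\label{rep2}
\|\nabla U\|_{L^2(J\times A_1)}\lesssim\beta+\sum_{n\geq1}n^{1/2}\sup_{|h|\leq1/n}\sum_{L\geq1/64}q_h(L).
\end{equation}
\end{lem}

\begin{proof}
Let $v=\sum_{L\geq\lambda}\chi_LU$, which equals $U$ for $r\geq\lambda$. Then
$$(i\partial_t+\Delta)v=H:=g+\sum_{L\geq\lambda}G_L,$$
where the commutator $g$ is supported in $A_\lambda$.

We first record $L^1$ bounds. If $|J|=1$, then \eqref{inner} gives
$$\|g\|_{L^1(J\times\R^3)}\lesssim\Big(\lambda\int_J\int_{A_\lambda}e\Big)^{1/2}\lesssim\lambda^{1/4}\kappa^{1/2}.$$
In the same way, for $\lambda\leq L\leq1$,
$$\|G_L\|_{L^1(J\times\R^3)}\lesssim(L^{1/2}\kappa)^{3/4}+\nu(L^{1/2}\kappa)^{1/2}.$$
For $L\geq1$ and $|J|=L^2$, H\"older's inequality gives the bound $L^2(\kappa^{3/4}+\nu\kappa^{1/2})$. Thus, for large $\rho$ and every interval $J$ of length $T\geq1$,
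\begin{equation}\label{L1}
\|g\|_{L^1(J\times\R^3)}+\sum_{\lambda\leq L\leq\sqrt T}\|G_L\|_{L^1(J\times\R^3)}\lesssim\beta T\log(2T).
\end{equation}

The orbit of $v$ is bounded in $H^1$ and precompact in $\dot H^1$. Hence $e^{-iT\Delta}v(T)\rightharpoonup0$ as $T\to\pm\infty$. We apply \eqref{inout} to $\delta_hv$ with $N=1/R$, and we represent the low frequencies by the Duhamel formula from the past. Letting $T_\pm\to\pm\infty$, we get
\begin{equation}\label{rep}
\delta_hv=P_{\leq N}\I^-\delta_hH+\sum_{k,\pm}\one_{\Pi_k^\pm}P_{k,N}\I^\pm\delta_hH .
\end{equation}
The estimates below show that these integrals converge on $J\times A_R$. Note that $\sum_Lq_h(L)<\infty$, by \eqref{q2} and Proposition \ref{apriori}(ii).

Let $t_0$ be the centre of $J$, and split
$$H=H_1+H_2,\qquad H_1(s)=\sum_{L\geq R/64}\one_{|s-t_0|\leq2^{14}L^2}\,G_L(s).$$
By the Strichartz estimates, $H_1$ contributes at most $C\sum_{L\geq R/64}q_h(L)$ to \eqref{rep1}.

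The function $H_2(s)$ is supported where $|y|\leq R/64$ or $|y|\leq|s-t_0|^{1/2}/64$, and the second case is needed only if $|s-t_0|>4R^2$. So for $t\in J$ and $x\in A_R$, this support and its translates by at most $|h|$ lie in
$$|y|\leq\tfrac14\big(|x|+N|s-t|\big).$$
Lemma \ref{kernel} therefore bounds the gradients of the high-frequency kernels in \eqref{rep} by $CR^{-4}(1+|s-t|/R^2)^{-3/2}$. The dispersive estimate gives the same bound for the low-frequency kernel. It follows that the contribution of $H_2$ is bounded pointwise on $J\times A_R$ by
$$C|h|R^{-4}\int\Big(1+\frac{|s-t_0|}{R^2}\Big)^{-3/2}\|H_2(s)\|_1\,ds .$$
By \eqref{L1}, this is $O(\beta|h|R^{-2}\log2R)$ if $R\geq1$, and $O(\beta|h|R^{-4})$ if $R\leq1$. A bounded function has $\St(J\times A_R)$ norm at most $CR^{3/2}$ times its supremum. This proves \eqref{rep1}.

For \eqref{rep2}, use the same decomposition with $R=1$ and with $\nabla$ in place of $\delta_h$. The part coming from $H_2$ is $O(\beta)$ pointwise. The part coming from $H_1$ is estimated by \eqref{smooth}.
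\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
For $|h|\leq\lambda/100$, let
$$Y=\sup_{L\geq\lambda}q_h(L)/w(L).$$
This is finite, since $q_h(L)=O(L^{-1/2})$ as $L\to\infty$ by \eqref{q2} and Proposition \ref{apriori}(ii). For $L\geq2^8\lambda$, estimates \eqref{q1} and \eqref{rep1} give
$$q_h(L)\lesssim\eta^2\sum_{L'\geq L/128}q_h(L')+\beta|h|w(L)\lesssim(\eta^2Y+\beta|h|)\,w(L).$$
For $L<2^8\lambda$, the last assertion of Lemma \ref{local} gives
$$q_h(L)/w(L)\lesssim\lambda^7\min(|h|^{1/2},\rho^2|h|).$$
If $\eta$ is small, we conclude that
\begin{equation}\label{key}
q_h(L)\lesssim w(L)\Big(\beta|h|+\lambda^7\min(|h|^{1/2},\rho^2|h|)\Big),\qquad L\geq\lambda .
\end{equation}
Divide \eqref{key} and \eqref{rep1} by $|h|$, let $h\to0$, and undo the scaling. This gives \eqref{stepdecay}.

In view of Lemma \ref{critical}, it remains to prove $S(1)\leq\kappa$. Since $q_h(L)$ is subadditive in $h$, estimate \eqref{key} extends to $|h|\leq1$ with $\lambda^6$ in place of $\lambda^7$. Hence \eqref{rep2} yields
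\begin{equation}\label{grad}
\|\nabla U\|_{L^2(J\times A_1)}\lesssim\beta+\lambda^6\sum_{n\geq1}\min(1,\rho^2n^{-1/2})\lesssim\beta+\lambda^6\log\rho\lesssim\beta .
\end{equation}
In the last step we used that $\lambda^6\log\rho$ is comparable to $\kappa$, which is less than $\beta$ for large $\rho$.

Next, sum \eqref{rep1} over $R\geq1$. By \eqref{key},
$$\|\delta_hU(t)\|_{L^2(r>1/2)}\lesssim\lambda\beta\qquad\text{for all }t\text{ and }|h|\leq\lambda/100 .$$
Let $U_*$ be the spatial mollification of $U$ at scale $\lambda/100$. Then $U-U_*$ and $\nabla U_*$ are $O(\beta)$ in $L^2(r>1/2)$. Hardy's inequality outside a ball, applied to $U_*$, gives
\begin{equation}\label{mass}
\sup_t\|U(t)\|_{L^2(A_1)}\lesssim\beta .
\end{equation}
By \eqref{grad}, \eqref{mass} and the Gagliardo--Nirenberg inequality, $\|U\|_{L^{8/3}L^4(J\times A_1)}\lesssim\beta$. Therefore
$$\int_J\int_{A_1}|U|^4\leq Z(1)^2\,\|U\|^2_{L^{8/3}L^4(J\times A_1)}\lesssim\beta^2 .$$
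Altogether $S(1)\lesssim\beta^2=\eta^2\kappa$, and so $S(1)\leq\kappa$ if $\eta$ is small.
\end{proof}

\subsection{The attractor}

We return to the original variables. By Proposition \ref{apriori}(ii), $U$ is controlled beyond some dyadic radius. Finitely many applications of Proposition \ref{step} show that it is controlled beyond $\rho_0$. Thus \eqref{stepdecay} holds for $L\geq\rho_0$ with a constant depending only on $V$.

Together with Proposition \ref{apriori}(i), this proves \eqref{decay}. Sobolev's inequality outside a ball then gives, for $L\geq2$,
\begin{equation}\label{L4}
\|U(t)\|_{L^4(A_L)}\lesssim L^{1/4}\|U(t)\|_{L^6(r>L/2)}\lesssim L^{-3/20}.
\end{equation}

To treat high frequencies we use Lemma \ref{localization}. Fix $N\in(0,1]$ and let $\rho$ be large. The set $\Gamma(t,\rho,N)$ defined there meets the support of $\chi_L$ only if $L\geq\rho/8$ and $|s-t|\leq8L/N\leq L^2$. So \eqref{stepdecay} gives
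$$\|\one_{\Gamma(t,\rho,N)}\nabla F(U)\|_\N\lesssim\rho^{-2/5}.$$
Apply the lemma and let $T_\pm\to\pm\infty$. The free terms tend weakly to zero, because the orbit of $U$ is precompact. Hence
$$\|(1-P_{\leq N})\nabla U(0)\|_2\to0\qquad\text{as }N\to\infty,$$
uniformly over all non-radiating $U$.

Thus $\{\nabla\phi:\phi\in\K\}$ is bounded in $L^2$, and tight in both space and frequency. By the Kolmogorov--Riesz theorem, $\K$ is precompact in $\dot H^1$. By \eqref{L4} it is also precompact in $L^4$. Now \eqref{attract} follows from Theorem \ref{thmA}.

Finally, suppose that $-\Delta+V$ has a negative eigenvalue. For $\omega>0$, the functional $E(Q)+\frac\omega2\|Q\|_2^2$ is coercive and weakly lower semicontinuous on $H^1$, so it has a minimizer $Q_\omega\geq0$. For small $\omega$ the minimum is at most $-c$, with $c>0$ independent of $\omega$. The function $e^{i\omega t}Q_\omega$ is a standing wave. Since free waves tend weakly to zero, $Q_\omega$ is a weak limit of elements of any set satisfying \eqref{attract}. It therefore suffices to show that $\|Q_\omega\|_2\to\infty$ as $\omega\to0$.

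If not, a subsequence converges weakly in $H^1$ to some $Q\geq0$ with
$$E(Q)\leq-c,\qquad\Delta Q=(V+Q^2)Q .$$
Then $Q>0$, by Harnack's inequality. As $-\Delta Q\leq|V|Q$, the local maximum estimate on balls of radius $r/2$ gives $Q\leq C_Qr^{-3/2}$ for large $r$. Thus $V+Q^2\leq r^{-2-2\theta}$ for some $\theta>0$ and all large $r$. The function $r^{-1}+r^{-1-\theta}$ is a subsolution for $-\Delta+r^{-2-2\theta}$ near infinity. The maximum principle gives $Q\geq c'/r$ there, which contradicts $Q\in L^2$. This completes the proof of Theorem \ref{thmB}. \qed

\section{Proof of Theorem \ref{thmA}}\label{secA}

In this section constants may depend on $\sup_t\|u(t)\|_{H^1}$.

We have $\|F(u(t))\|_1\leq C$. The dispersive estimate therefore shows that $e^{-it\Delta}u(t)$ converges weakly in $H^1$ to some $u_+$ as $t\to+\infty$. It also gives
\begin{equation}\label{past}
\|e^{iT\Delta}u(t-T)-e^{it\Delta}u(0)\|_\infty\lesssim T^{-1/2},\qquad0<T\leq t .
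\end{equation}
No other choice of $u_+$ is possible, since a nonzero free wave is not precompact in $\X$. Put $u_b(t)=u(t)-e^{it\Delta}u_+$. We proceed in three steps.

\medskip
\emph{Step 1.} We claim that
\begin{equation}\label{tight}
\theta(R):=\sup_{t\geq0}\|u(t)\|^2_{(L^{12/5}\cap L^3)(r>R)}\to0\qquad\text{as }R\to\infty .
\end{equation}
Otherwise, by continuity in time and Lions' vanishing lemma \cite{L}, there are $t_n\to\infty$ and $|x_n|\to\infty$ such that $u(t_n,x_n+\cdot)$ has a nonzero weak limit in $H^1$. Along a subsequence, $u(t_n+s,x_n+\cdot)\rightharpoonup U(s)$ for every $s$. By local compactness and uniqueness, $U$ is a nonzero solution of \eqref{nls} with $V=0$.

Since $\|e^{it_n\Delta}u(0)\|_4\to0$, estimate \eqref{past} gives $\|e^{iT\Delta}U(-T)\|_\infty\lesssim T^{-1/2}$. By the theorem of Ginibre and Velo \cite{GV}, $e^{iT\Delta}U(-T)$ converges in $H^1$ as $T\to\infty$. The limit must be zero, which contradicts conservation of mass.

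\medskip
\emph{Step 2.} Let $z=\nabla u$, $H=\nabla F(u)$ and $I=[0,T_+]$. Fix $t_0\in I$, and for $0<\mu\leq1$ put
$$y(\mu)=\big\|\one_{\{r>\mu|s-t_0|^{3/5}\}}\,z\big\|_{L^2(I;\,L^6+L^\infty)}.$$
We claim that
\begin{equation}\label{exterior}
y(1)\leq C_u,\qquad\text{uniformly in }t_0\text{ and }T_+ .
\end{equation}
We shall use that, for $R\geq1$ and any set $\Omega\subset\{r>R\}$,
\begin{equation}\label{Hext}
\|H(s)\|_{L^{6/5}(\Omega)}\leq C_0\,\theta(R)\|z(s)\|_{(L^6+L^\infty)(\Omega)}+CR^{1-\sigma},
\end{equation}
where $C_0$ is absolute. This follows from H\"older's inequality.

Translate time so that $t_0=0$. Fix $R_0\geq1$ and put $s_\mu=(4R_0/\mu^2)^5$. By \eqref{short}, the times $|t|\leq s_\mu$ contribute $O(s_\mu^{1/2})$ to $y(\mu)$. For $|t|>s_\mu$ we use \eqref{inout} in the region $r>\rho$, with
$$\rho=\mu|t|^{3/5},\qquad N=\mu|t|^{-2/5}.$$
By Bernstein's inequality, $\|P_{\leq N}z(t)\|_\infty\lesssim|t|^{-3/5}$, which is square integrable. The free terms are bounded in $L^2L^6$.

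Write $H=H_0+H_1+H_2$. Here $H_0$ is the restriction of $H$ to $|s|\leq s_\mu$, and $H_1$ is its restriction to $|s|>s_\mu$, $r>\mu|s|^{3/5}/4$. On the support of $H_1$ we have $r>R_0$. By \eqref{short} and \eqref{Hext},
$$\|H_0+H_1\|_{L^2L^{6/5}}\leq Cs_\mu^{1/2}+C\mu^{1-\sigma}+C_0\,\theta(R_0)\,y(\mu/4).$$
The endpoint Strichartz estimate and the uniform boundedness of $P_{k,N}$ on $L^6$ control the contribution of these two terms.

By concavity, $\mu|s|^{3/5}\leq\rho+N|s-t|$ for every $s$. So Lemma \ref{interior} applies to $H_2$. With $m=5$, it bounds the contribution of $H_2$ at time $t$ by $C\mu^{-11}|t|^{-3/5}$ in $L^6(r>\rho)$. In summary,
$$y(\mu)\leq C(R_0)\,\mu^{-B}+C_1\theta(R_0)\,y(\mu/4),\qquad B=\max(11,\sigma),$$
with $C_1$ absolute. Choose $R_0$ so that $4^BC_1\theta(R_0)\leq1/2$, and iterate from $\mu=1$. The remainder tends to zero, because $y$ is bounded by $\|z\|_{L^2(I;L^6)}<\infty$. This proves \eqref{exterior}.

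\medskip
\emph{Step 3.} Fix $N\in(0,1]$. If $\rho$ is large, then $r>\max(\rho/4,|s-t|^{3/5})$ on the set $\Gamma(t,\rho,N)$ of Lemma \ref{localization}. By \eqref{tight}, \eqref{exterior} and \eqref{Hext},
$$\|\one_{\Gamma(t,\rho,N)}H\|_{L^2L^{6/5}}\to0\qquad\text{as }\rho\to\infty,$$
uniformly in $t$ and $T_+$. We apply that lemma with $T_-=0$ and let $T_+\to\infty$. Its conclusions then hold for the weak limit
$$(1-P_{\leq N})\nabla u(t)-\sum_k\Big(\one_{\Pi_k^+}P_{k,N}e^{it\Delta}\nabla u_++\one_{\Pi_k^-}P_{k,N}e^{it\Delta}\nabla u(0)\Big).$$
For every $f\in L^2$ we have $\|\one_{\Pi_k^-}P_{k,N}e^{it\Delta}f\|_2\to0$ as $t\to+\infty$. This follows from Lemma \ref{kernel} when $f$ has compact support, and in general by density. So the expression above equals $(1-P_{\leq N})\nabla u_b(t)+o_{L^2}(1)$. Since $\|P_{\leq N}\nabla u_b\|_2\lesssim N$, we obtain
$$\lim_{\rho\to\infty}\limsup_{t\to\infty}\|\nabla u_b(t)\|_{L^2(r>\rho)}=\lim_{N\to\infty}\limsup_{t\to\infty}\|(1-P_{\leq N})\nabla u_b(t)\|_2=0 .$$
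As $u_b$ is continuous and bounded in $H^1$, the set $\{u_b(t):t\geq0\}$ is precompact in $\dot H^1$. By interpolation it is precompact in $\X$.

Finally, let $u_b(t_n)\to\phi$ with $t_n\to\infty$. Then $\phi\in H^1$ and $u(t_n)\rightharpoonup\phi$. If $U$ is the solution with datum $\phi$, local compactness and uniqueness give $u(t_n+s)\rightharpoonup U(s)$ for each $s\in\R$. Hence $u_b(t_n+s)\rightharpoonup U(s)$ as well. The orbit of $U$ therefore lies in the compact closure of $\{u_b(t):t\geq0\}$, and $\phi\in\K$. \qed

\section{Appendix}

\subsection{Linear estimates}

Given $T_-\leq t\leq T_+$, possibly infinite, put
$$\I^\pm H(t)=i\int_t^{T_\pm}e^{i(t-s)\Delta}H(s)\,ds .$$
We use the following standard results.
\begin{itemize}
\item The dispersive estimate $\|e^{it\Delta}\|_{L^{p'}\to L^p}\lesssim|t|^{-3(1/2-1/p)}$, $2\leq p\leq\infty$.
\item The Strichartz estimates \cite{KT}. Data in $L^2$ and sources in $\N+L^2L^{6/5}$ give solutions in $L^qL^p$ whenever $2/q+3/p=3/2$ and $q\geq2$.
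\item Local smoothing \cite{CS}, \cite{Sj}, \cite{V}. The free flow maps $L^2$ into $L^2_{loc}(\R;H^{1/2}_{loc})$.
\item The Christ--Kiselev lemma \cite{CK}. A bounded integral operator from $L^p_t$ to $L^q_t$ with $p<q$ remains bounded when its kernel is restricted to $s<t$ or to $s>t$.
\end{itemize}

The dispersive estimate with $p=4$ and fractional integration give
\begin{equation}\label{exotic}
\Big\|\int_{t_1}^te^{i(t-s)\Delta}H(s)\,ds\Big\|_{L^8L^4}\lesssim\|H\|_{L^{8/3}L^{4/3}}.
\end{equation}
Now let $J$ and the ball $\mathcal B$ have bounded size. Suppose that $(i\partial_t+\Delta)v=c$, with $c$ supported in $J\times\mathcal B$, and let $t_1\in J$. The dual of local smoothing, the Strichartz estimates in $H^{1/2}$ and the Christ--Kiselev lemma give
\begin{equation}\label{half}
\|v\|_{L^8L^4(J\times\R^3)}+|h|^{-1/2}\|\delta_hv\|_{\St(J)}\lesssim\|v(t_1)\|_{H^1}+\|c\|_{L^2L^2}.
\end{equation}

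In the opposite direction, local smoothing and the Christ--Kiselev lemma give a gain of $n^{-1/2}$ for sources in $\N$ at frequency $n\geq1$. The Littlewood--Paley piece of $H$ at frequency $n$ is bounded by $C\sup_{|h|\leq1/n}\|\delta_hH\|_\N$. The gradient of the low-frequency piece has the same bound with $n=1$. Hence
\begin{equation}\label{smooth}
\|\nabla\I^\pm H\|_{L^2(J\times\mathcal B)}\lesssim\sum_{n\geq1}n^{1/2}\sup_{|h|\leq1/n}\|\delta_hH\|_\N .
\end{equation}

Finally, let $u$ be a solution of \eqref{nls} with $\sup_t\|\nabla u\|_2\leq A$. The inequalities of H\"older, Sobolev and Strichartz give, for any interval $J$,
\begin{equation}\label{short}
\|\nabla F(u(t))\|_{6/5}\leq C(A),\qquad\|\nabla u\|_{\St(J)}+\|\nabla u\|_{L^2(J;L^6)}\leq C(A)(1+|J|^{1/2}).
\end{equation}
These bounds do not involve the mass.

\subsection{Incoming and outgoing waves}

Let $P_{\leq N}$ be a smooth Fourier multiplier equal to $1$ for $|\xi|\leq N$ and to $0$ for $|\xi|\geq2N$. Choose a finite smooth partition of unity $\{\zeta_k\}$ on the unit sphere, with $\zeta_k$ supported within distance $1/4$ of a unit vector $e_k$. Put
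$$P_{k,N}=\zeta_k(D/|D|)(1-P_{\leq N}),\qquad\Pi_k^\pm=\{\pm x\cdot e_k>0\}.$$
The operators $P_{k,N}$ are bounded on $L^p$, $1<p<\infty$, uniformly in $N$. If $(i\partial_t+\Delta)z=H$, the two Duhamel formulas give
\begin{equation}\label{inout}
(1-P_{\leq N})z(t)=\sum_{k,\pm}\one_{\Pi_k^\pm}P_{k,N}\Big(e^{i(t-T_\pm)\Delta}z(T_\pm)+\I^\pm H(t)\Big).
\end{equation}

\begin{lem}\label{kernel}
Let $K_\tau(x-y)$ be the kernel of $P_{k,N}e^{-i\tau\Delta}$. Suppose that $\pm\tau\geq0$, $x\in\Pi_k^\pm$ and $|y|\leq(|x|+N|\tau|)/4$. Then, for $j=0,1$ and every $m>4$,
$$|\nabla^jK_\tau(x-y)|\leq C_mN^{3+j}\big(N(|x|+N|\tau|)\big)^{-m}.$$
\end{lem}

\begin{proof}
The phase is $(x-y)\cdot\xi+\tau|\xi|^2$. On the support of the symbol we have $\pm x\cdot\xi\geq-|x||\xi|/4$, and so $|x+2\tau\xi|\geq(|x|+2|\tau||\xi|)/2$. The gradient of the phase therefore has length at least $(|x|+|\tau||\xi|)/4$. Its Hessian is $2\tau$ times the identity. On the dyadic piece $|\xi|\sim M\geq N$, repeated integration by parts gives the bound $C_mM^{3+j}(M(|x|+M|\tau|))^{-m}$. Summing over $M$ proves the lemma.
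\end{proof}

\begin{lem}\label{interior}
Let $\rho,\delta\geq0$ with $\rho+N\delta\geq1$. Suppose that $\sup_s\|H(s)\|_{6/5}\leq1$, and that $H$ is supported where $|s-t|\geq\delta$ and $|y|\leq(\rho+N|s-t|)/4$. Then, for $p=2,6$ and every $m\geq2$,
$$\|\one_{\Pi_k^\pm}P_{k,N}\I^\pm H(t)\|_{L^p(r>\rho)}\leq C_mN^{-1}\big(N(\rho+N\delta)\big)^{-m}.$$
\end{lem}

\begin{proof}
By H\"older's inequality, $\|H(s)\|_1\lesssim(\rho+N|s-t|)^{1/2}$. Apply Lemma \ref{kernel} with exponent $m+3$ and integrate in $s$. This gives the pointwise bound $C_mN^{-1-m}(|x|+N\delta)^{-3/2-m}$ for $|x|>\rho$. Now integrate in $x$.
\end{proof}

\begin{lem}\label{localization}
Let $u$ be a solution with $\sup_t\|\nabla u\|_2\leq A$, and let $I=[T_-,T_+]$ be finite. For $t\in I$ put
$$\Gamma(t,\rho,N)=\{(s,y)\in I\times\R^3:\ |y|>(\rho+N|s-t|)/4\},$$
$$\mathcal Z_N(t)=(1-P_{\leq N})\nabla u(t)-\sum_{k,\pm}\one_{\Pi_k^\pm}P_{k,N}e^{i(t-T_\pm)\Delta}\nabla u(T_\pm).$$
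Suppose that
$$\|\one_{\Gamma(t,\rho,N)}\nabla F(u)\|_{\N+L^2L^{6/5}}\leq\varpi(\rho,N),$$
where $\varpi(\rho,N)\to0$ as $\rho\to\infty$ for each $N\in(0,1]$. Then
\begin{itemize}
\item[(i)] $\|\mathcal Z_N(t)\|_{L^2(r>\rho)}\to0$ as $\rho\to\infty$, for each $N\in(0,1]$;
\item[(ii)] $\|\mathcal Z_N(t)\|_2\to0$ as $N\to\infty$.
\end{itemize}
The rates depend only on $A$, $\varpi$ and $V$, and in (i) on $N$.
\end{lem}

\begin{proof}
By \eqref{inout}, $\mathcal Z_N(t)$ is the sum of the Duhamel terms with source $H=\nabla F(u)$.

For (i), the part of $H$ in $\Gamma(t,\rho,N)$ contributes $O(\varpi(\rho,N))$ by the Strichartz estimates. The rest is covered by \eqref{short} and Lemma \ref{interior}.

For (ii), fix $\delta>0$ and a large $\rho$. The times $|s-t|<\delta$ contribute $O(\delta^{1/2})$ by \eqref{short}. The remaining part of $\Gamma(t,\rho,1)$ contributes $O(\varpi(\rho,1))$. If $N\geq1+\rho/\delta$, what is left is supported where $|s-t|\geq\delta$ and $|y|\leq N|s-t|/4$. By Lemma \ref{interior}, its contribution tends to zero as $N\to\infty$. Then let $\delta\to0$ and $\rho\to\infty$.
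\end{proof}

\subsection{The multiplier inequality}

For $\ell>0$ and $0\leq\varepsilon\leq1$, put
$$\varphi=\varphi_\ell=\Big(\frac r{\ell+r}\Big)^{2+\varepsilon},\qquad D_\ell U=\partial_rU+\Big(\frac1r-\frac3{2(\ell+r)}\Big)U .$$
Let $\chi=1$, or else let $\chi=\chi^0(r/\rho)$ with $\rho\geq\ell$. Here $0\leq\chi^0\leq1$ is a fixed smooth function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Denoting the tangential gradient by $\nabla^\perp$, define
$$\M_\ell=\int\chi\varphi\,\Im(\bar U\partial_rU),$$
$$\D_\ell=\int\chi\Big\{\varphi'\Big(|D_\ell U|^2+\frac{|U|^2}{(\ell+r)^2}\Big)+\frac\varphi r\big(|\nabla^\perp U|^2+|U|^4\big)\Big\}.$$
Note that $\D_\ell\gtrsim\ell^{-1}\int_{A_\ell}e$.

\begin{lem}\label{morawetz}
Every solution $U$ satisfies
\begin{equation}\label{mor1}
\M_\ell'\geq\D_\ell-\int\chi\varphi\Big(\frac{C\varepsilon\ell^2}{r^3(\ell+r)^2}+|\nabla V|\Big)|U|^2-\frac C\rho\int_{A_{2\rho}}e .
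\end{equation}
If $\varepsilon\leq\min(1/2,\sigma-2)$, then
\begin{equation}\label{mor2}
\M_\ell'\geq\tfrac12\D_\ell-C\varepsilon\ell^{-2}-C\min(1,\ell^{-2-\varepsilon})-\frac C\rho\int_{A_{2\rho}}e .
\end{equation}
The last terms are absent when $\chi=1$, and $C$ depends only on $V$.
\end{lem}

\begin{proof}
Let $a$ be radial with $a'=\chi\varphi$. The virial identity (see for instance \cite{T3}) reads
$$\M_\ell'=\int2D^2a(\nabla U,\nabla\bar U)-\tfrac12\Delta^2a\,|U|^2+\tfrac12\Delta a\,|U|^4-\nabla a\cdot\nabla V\,|U|^2 .$$
It extends to $H^1$ solutions by approximation, since $\nabla a$, $D^2a$ and $\nabla\Delta a$ are bounded.

Suppose first that $\chi=1$, and scale to $\ell=1$. Put $g=\varphi'$, $s=1+r$ and $j=3/(2s)$. We have
$$D^2a(\nabla U,\nabla\bar U)=g|\partial_rU|^2+\frac\varphi r|\nabla^\perp U|^2,\qquad\Delta a\geq\frac{2\varphi}r,\qquad\Delta^2a=g''+\frac{4g'}r .$$
Completing the square gives
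\begin{equation}\label{square}
2g|\partial_rU|^2-\tfrac12\Delta^2a\,|U|^2=2g|D_1U|^2+p_g|U|^2-\operatorname{div}\Big(2g\Big(\frac1r-j\Big)|U|^2\frac xr\Big),
\end{equation}
where $p_g=-2(gj)'-2gj^2-g''/2$.

For $g_0=r/s^3$, a direct computation gives $p_{g_0}=3g_0/(2s^2)$. Our $g$ equals $(2+\varepsilon)g_0\vartheta$ with $\vartheta=(r/s)^\varepsilon$, and
$$\vartheta'=\frac{\varepsilon\vartheta}{rs},\qquad|\vartheta''|\lesssim\frac{\varepsilon\vartheta}{r^2s}.$$
Consequently
$$p_g=\frac{3g}{2s^2}-(2+\varepsilon)\Big(2g_0j\vartheta'+g_0'\vartheta'+\tfrac12g_0\vartheta''\Big)\geq\frac{3g}{2s^2}-\frac{C\varepsilon\varphi}{r^3s^2}.$$
This proves \eqref{mor1} for $\chi=1$.

In general, we multiply \eqref{square} by $\chi$ before integrating. All terms containing derivatives of $\chi$ are supported in $A_{2\rho}$, where $|\partial_r^i\varphi|\lesssim\rho^{-i}$. They are therefore bounded by $C\rho^{-1}\int_{A_{2\rho}}e$.

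To deduce \eqref{mor2}, apply Young's inequality to the middle term of \eqref{mor1}, using half of the quartic term in $\D_\ell$. The remainder is at most
$$C\varepsilon^2\int\frac{\varphi\,\ell^4}{r^5(\ell+r)^4}\,dx+C\int\varphi\,r\,|\nabla V|^2\,dx\lesssim\varepsilon\ell^{-2}+\min(1,\ell^{-2-\varepsilon}),$$
where the first term is absent if $\varepsilon=0$.
\end{proof}

\end{document}
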